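\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\AEx}{AE}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\N{{\mathbb N}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}

\begin{document}

\title{On weakly infinite-dimensional compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 54F45, 55M10; Secondary 55Q55, 55P60, 57N60}

\begin{abstract}
We construct an infinite-dimensional compact metric space $X$ of stable
cohomotopy dimension 2, which answers a question of Nowak. We show that $X$ is
weakly infinite-dimensional and is not a $C$-space, so these two classes of
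compacta are different. Moreover, $X$ contains a compactum of positive dimension
in which every subspace of positive dimension has the same two properties. We also
obtain a cell-like image of $S^5$ which is infinite-dimensional and weakly
infinite-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

Weak infinite dimensionality is a classical notion of dimension theory which goes
back to the work of Alexandroff in the 1940s. A separable metrizable space $Y$ is
{\em weakly infinite-dimensional} if for every sequence $(A_i,B_i)$ of pairs of
disjoint closed subsets of $Y$ there are partitions $L_i$ between $A_i$ and $B_i$
with $\bigcap_i L_i=\emptyset$. Finite-dimensional spaces satisfy this condition
and the Hilbert cube does not.

Most theorems that carry finite-dimensional arguments over to infinite dimensions
use a different condition, due to Haver~\cite{Ha} and to Addis and
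Gresham~\cite{AG}. The space $Y$ is a {\em $C$-space} if for every sequence
$\U_1,\U_2,\dots$ of open covers there are families $\V_n$ of pairwise disjoint
open sets such that $\V_n$ refines $\U_n$ and $\bigcup_n\V_n$ covers $Y$.
There are implications~\cite{AG},\cite{E}
$$
(\ast)\ \ \ \text{countable-dimensional}\ \Rightarrow\ C\text{-space}\
\Rightarrow\ \text{weakly infinite-dimensional}.
$$
R.~Pol~\cite{P1} found a compactum showing that the first one cannot be reversed.

We consider two problems. The first concerns the other implication in $(\ast)$
and is as old as the notion of a $C$-space (see~\cite{E},\cite{F}):

{\em Is every weakly infinite-dimensional compactum a $C$-space?}

The second was stated by Nowak~\cite{N}:

{\em Is the stable cohomotopy dimension $\dim_\pi X$ of a compactum $X$ always
equal to its covering dimension $\dim X$?}

The second problem is the stable cohomotopy version of Alexandroff's problem on the
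cohomological dimension $\dim_\Z$. Dranishnikov~\cite{Dr1} solved the latter by
constructing an infinite-dimensional compactum with finite $\dim_\Z$, and Dydak
and Walsh~\cite{DW} gave an example with $\dim_\Z=2$. By the work of
Ancel~\cite{An} no such example is a $C$-space. As far as we know, it has been
open whether one can be weakly infinite-dimensional. A counterexample to the first
problem was announced by Borst in a preprint of 2005~\cite{Bo}. We know of no
published version of it and we do not use it.

In this paper we answer both questions in the negative.

\begin{thm}\label{main}
There is a compactum $X$ with
$$\dim_\pi X=\dim_\Z X=2\qquad\text{and}\qquad \dim X=\infty.$$
It is not a $C$-space, whereas every subspace of every finite power of $X$ is
weakly infinite-dimensional.
\end{thm}

The value 2 is the least possible. We deduce that there is a hereditarily
infinite-dimensional compactum which is weakly infinite-dimensional
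(Theorem~\ref{hered}), and that a cell-like map onto a weakly infinite-dimensional
compactum can raise dimension (Corollary~\ref{cell}).

The idea comes from the theory of the Lusternik--Schnirelmann category. Iwase's
counterexamples to Ganea's conjecture~\cite{Iw} rest on Berstein--Hilton invariants
that are nonzero but die after several suspensions. Dranishnikov~\cite{Dr3} used
this to find a closed manifold whose square has category less than twice its own:
the obstruction on a product cell is a join of obstructions, the join is a
suspension, and the suspension is trivial. We apply the same mechanism to families
of pairs $(A_i,B_i)$. Adding a pair to a family joins its obstruction with a map
to $S^0$, so a stably trivial obstruction disappears once enough pairs are added.
Property $C$, on the other hand, detects unstable classes. Hence we need a
compactum in which all obstructions of high degree are stably trivial while one
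unstable class survives. For that class we take the element of $\pi_{13}(S^3)$
used in~\cite{Dr3}.

The compactum is built by the method of Dydak and Walsh~\cite{DW} (see also
Levin~\cite{L2}), with $\Omega^\infty\Sigma^\infty S^m$ added to the
Eilenberg--MacLane complexes. This is possible because of a theorem of
McGibbon~\cite{Mc} on infinite loop spaces.

\section{Preliminaries}

\subsection{Extension of maps}
A compactum is a compact metrizable space, $I=[-1,1]$, and $[X,K]$ is the set of
free homotopy classes of maps. The letter $K$ denotes a space of the homotopy type
of a CW complex. If $X$ is the limit of an inverse sequence of compacta $X_n$, then
\begin{equation}\label{cont}
[X,K]=\varinjlim\,[X_n,K].
\end{equation}
We write $K\in\AEx(X)$ if the restriction $[X,K]\to[A,K]$ is onto for every closed
$A\subset X$. This property passes to closed subsets of $X$ and depends only on
the homotopy type of $K$. Recall that $\dim X\le n$ if and only if
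$S^n\in\AEx(X)$, and $\dim_\Z X\le n$ if and only if $K(\Z,n)\in\AEx(X)$.

Let $QS^m$ be the mapping telescope of the suspension maps
$$S^m\to\Omega S^{m+1}\to\Omega^2S^{m+2}\to\cdots.$$
It has the homotopy type of a countable simplicial complex, and
$\Omega QS^{m+1}\simeq QS^m$. The stable cohomotopy groups of a compactum are
$$\pi_s^m(X)=[X,QS^m]=\varinjlim_k\,[X,\Omega^kS^{m+k}].$$
The {\em stable cohomotopy dimension} $\dim_\pi X$ is the least $n\ge 0$ such that
$QS^m\in\AEx(X)$ for all $m\ge n$ (see~\cite{Dr2},\cite{N}). Since $S^1=K(\Z,1)$
is a homotopy retract of $QS^1$, each of the inequalities $\dim_\pi X\le1$ and
$\dim_\Z X\le 1$ implies $\dim X\le 1$.

\subsection{Property $C$ and cell-like maps}
A subcompactum of the Hilbert cube $I^\infty$ is {\em cell-like} if it is nonempty
and each of its neighborhoods $W$ contains a neighborhood that contracts to a
point in $W$. This does not depend on the embedding. A map is {\em cell-like} if
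all its point preimages are cell-like.

\begin{thm}[Edwards--Walsh \cite{W2}]\label{EW}
If $X$ is a compactum with $\dim_\Z X\le n$, then there is a cell-like map
$r:Y\to X$ of a compactum $Y$ with $\dim Y\le n$.
\end{thm}

The next statement is known~\cite{An}. We include the short argument, which goes
back to Haver~\cite{Ha}.

\begin{prop}\label{ancel}
Let a compactum $X$ be a $C$-space with $\dim_\Z X<d$. Then every map
$f:X\to S^d$ is null-homotopic.
\end{prop}

\begin{proof}
Take a cell-like map $r:Y\to X$ with $\dim Y<d$ and $Y\subset I^\infty$. Then
$f\circ r$ is null-homotopic. So the map $(x,y)\mapsto f(x)$ is null-homotopic on
$\Gamma=\{(r(y),y)\mid y\in Y\}\subset X\times I^\infty$, and hence on an open
neighborhood $G_0$ of $\Gamma$. It suffices to find a map $s:X\to I^\infty$ whose
graph lies in $G_0$.

Suppose an open neighborhood $G_{n-1}$ of $\Gamma$ is given. Since $r$ is a
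cell-like map of compacta, there is a finite open cover $\U_n$ of $X$ and, for
each $U\in\U_n$, an open set $O_U\supset r^{-1}(\overline U)$ in $I^\infty$ with a
homotopy $c_U:O_U\times[0,1]\to I^\infty$ from the inclusion to a constant map,
such that $\overline U\times\operatorname{im}c_U\subset G_{n-1}$. Put
$$G_n=G_{n-1}\setminus\bigcup_{U\in\U_n}\overline U\times(I^\infty\setminus O_U).$$
This is again an open neighborhood of $\Gamma$.

By property $C$ and compactness there are disjoint open families
$\V_1,\dots,\V_m$ which refine $\U_1,\dots,\U_m$ and together cover $X$. Let $W_n$
be the union of the members of $\V_n$. By downward induction we define maps
$s_n:W_n\cup\dots\cup W_m\to I^\infty$ with graph in $G_{n-1}$, starting from the
empty map $s_{m+1}$. Let $W$ be the domain of $s_{n+1}$. Choose a function
$\lambda:W\cup W_n\to[0,1]$ equal to 0 near $W\setminus W_n$ and to 1 near
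$W_n\setminus W$. Put $s_n=s_{n+1}$ on $W\setminus W_n$. For each $V\in\V_n$ fix
$U\in\U_n$ containing $V$, and put
$$s_n(x)=c_U(s_{n+1}(x),\lambda(x))\quad\text{for }x\in V\cap W.$$
This makes sense because the graph of $s_{n+1}$ lies in $G_n$. On $V\setminus W$
let $s_n$ be the constant value of $c_U(\cdot,1)$. Then $s_n$ is continuous and its
graph lies in $G_{n-1}$. Take $s=s_1$.
\end{proof}

\subsection{Homotopy groups of spheres}
Put $T=\Omega^4S^3$. By Serre's theorem all the groups
$\pi_i(T)=\pi_{i+4}(S^3)$, $i\ge0$, are finite. For any space $W$ the set $[W,T]$
is a group, and it is finite if $W$ is a compact polyhedron. The 3-primary
component of $\pi_{13}(S^3)$ is $\Z_3$, generated by
$\alpha_1(3)\circ\alpha_2(6)$~\cite{T}. Let
$$\psi:S^9\to T$$
be the adjoint of this generator. We only use that $\psi\ne0$ in $[S^9,T]$.

\subsection{The Sullivan conjecture}
In this subsection all spaces have the homotopy type of CW complexes. A map
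$W\to W'$ is a {\em $T$-equivalence} if $\Map(W',T)\to\Map(W,T)$ is a weak homotopy
equivalence. A space $W$ is {\em $T$-acyclic} if $W\to pt$ is a $T$-equivalence.
As $T$ is a loop space, this holds exactly when the space of pointed maps
$\Map_*(W,T)$ is weakly contractible.

\begin{thm}[Miller \cite{Mi}]\label{miller}
If $G$ is a locally finite discrete group and $L$ is a connected
finite-dimensional CW complex, then $\Map_*(BG,L)$ is weakly contractible.
\end{thm}

We need three standard facts.
\begin{enumerate}
\item[(a)] The space $BG$ is $T$-acyclic for locally finite $G$. This is
Theorem~\ref{miller} with $L=S^3$, looped four times.
\item[(b)] A map inducing isomorphisms in cohomology with coefficients in every
finite abelian group is a $T$-equivalence. This follows by obstruction theory,
since the components of $T$ are simple spaces with finite homotopy groups.
\item[(c)] A fibration with $T$-acyclic fibers is a $T$-equivalence. This is
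Zabrodsky's lemma~\cite{Mi},\cite{Dw}. In particular, a connected space $B$ is
$T$-acyclic if $\Omega B$ is.
\end{enumerate}

The assertion about $QS^m$ below is a special case of McGibbon's
theorem~\cite{Mc}.

\begin{prop}\label{acyclic}
The spaces $K(\Z,2)$ and $QS^m$, $m\ge2$, are $T$-acyclic.
\end{prop}

\begin{proof}
The Bockstein map $B(\Q/\Z)\to K(\Z,2)$ has homotopy fiber $K(\Q,1)$, whose
reduced cohomology with finite coefficients vanishes. By (a) and (b), $K(\Z,2)$ is
$T$-acyclic.

Let $Q_0S^0$ be the base point component of $QS^0$, and let $\Sigma_\infty$ be the
group of finitely supported permutations of $\N$. By the Barratt--Priddy--Quillen
theorem~\cite{BP} there is a map $B\Sigma_\infty\to Q_0S^0$ inducing an isomorphism
in integral homology. The group $\Sigma_\infty$ is locally finite, so $Q_0S^0$ is
$T$-acyclic by (a) and (b).

Let $F$ be the 2-connected cover of $QS^2$. Then $\Omega^2F\simeq Q_0S^0$, and two
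applications of (c) show that $F$ is $T$-acyclic. Applying (c) to the fibration
$F\to QS^2\to K(\Z,2)$ we see that $QS^2$ is $T$-acyclic. For $m>2$ use (c) and
$\Omega QS^m\simeq QS^{m-1}$.
\end{proof}

\section{The example}

\subsection{Resolution of a polyhedron}
The following is the inductive step of the construction from~\cite{DW}.

\begin{prop}\label{step}
Let $K$ be a countable $T$-acyclic simplicial complex. Let $P$ be a compact
polyhedron, $\alpha\in[P,T]$ a nonzero element, $A\subset P$ a compact
subpolyhedron, and $g:A\to K$ a PL map. Then there are a compact polyhedron $P'$
and a PL map $p:P'\to P$ such that $p^*\alpha\ne0$ and the map
$g\circ p:p^{-1}(A)\to K$ extends over $P'$.
\end{prop}

\begin{proof}
Extend $g$ to a PL map of a regular neighborhood $N$ of $A$, and let $R$ be the
closure of $P\setminus N$. Thus $P=N\cup R$ and $A\cap R=\emptyset$. Write $K$ as
an increasing union of finite subcomplexes $K_i\supset g(N)$, and put
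$$P_i'=\{(x,g(x))\mid x\in N\}\cup(R\times K_i)\subset P\times K_i.$$
These are compact polyhedra. Let $P'_\infty$ be their union with the weak topology
and let $p:P'_\infty\to P$ be the first projection. The second projection
$P'_\infty\to K$ agrees with $g\circ p$ on $p^{-1}(A)$.

The map $p$ is a map of pushouts along the cofibration $N\cap R\subset N$,
$$N\cup_{N\cap R}(R\times K)\longrightarrow N\cup_{N\cap R}R.$$
It is the identity on $N$ and on $N\cap R$. The projection $R\times K\to R$ is a
$T$-equivalence, because $\Map(R\times K,T)=\Map(R,\Map(K,T))$. Since
$\Map(-,T)$ takes both pushouts to homotopy pull-backs, $p$ is a $T$-equivalence.
Hence $p^*\alpha\ne0$ in $[P'_\infty,T]$.

The groups $[P_i',\Omega T]$ are finite, so their $\varprojlim^1$ vanishes. By
Milnor's exact sequence, $[P'_\infty,T]\to\varprojlim[P'_i,T]$ is injective.
Therefore $p^*\alpha$ is nonzero on some $P'_i$, which we take for $P'$.
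\end{proof}

\subsection{Compactum $X$}
Fix countable simplicial complexes homotopy equivalent to $K(\Z,2)$ and to $QS^m$,
$m\ge2$. Let $\mathcal K$ be this countable collection.

\begin{prop}\label{X}
There is a compactum $X$ such that
\begin{enumerate}
\item $\dim_\pi X\le 2$ and $\dim_\Z X\le 2$;
\item there is a map $X\to S^9$ which is not null-homotopic;
\item $X$ is not a $C$-space and $\dim X=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct an inverse sequence of triangulated compact polyhedra and PL maps
$$S^9=P_1\leftarrow P_2\leftarrow P_3\leftarrow\cdots$$
such that the pull-back of $\psi$ to each $P_n$ is nonzero. Denote the bonding maps
by $p^n_m:P_n\to P_m$.

A {\em problem on $P_m$} is a simplicial map $g:A\to K$, where $K\in\mathcal K$
and $A$ is a subcomplex of an iterated barycentric subdivision of $P_m$. There are
countably many problems on each $P_m$. At step $n$ we take one problem $g:A\to K$
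on some $P_m$ with $m\le n$, and apply Proposition~\ref{step} to the class
$(p^n_1)^*\psi$ and the map $g\circ p^n_m:(p^n_m)^{-1}(A)\to K$. This is allowed by
Proposition~\ref{acyclic}, and it gives $P_{n+1}\to P_n$. Using a diagonal
enumeration, we arrange that every problem on every $P_m$ is taken at some step.

Let $X=\varprojlim P_n$, with projections $p_m:X\to P_m$. For every problem
$g:A\to K$ on $P_m$ the map $g\circ p_m:p_m^{-1}(A)\to K$ extends over $X$.

Proof of (1). Let $B\subset X$ be closed and let $f:B\to K$, $K\in\mathcal K$.
Since $B=\varprojlim p_m(B)$, by (\ref{cont}) the map $f$ is homotopic to
$g_0\circ p_m|_B$ for some $m$ and some $g_0:p_m(B)\to K$. Extend $g_0$ to a
neighborhood of $p_m(B)$ and take a simplicial approximation on a fine subdivision.
We get a problem $g:A\to K$ on $P_m$ with $A\supset p_m(B)$ and
$f\simeq g\circ p_m|_B$. The last map extends over $X$. Thus $K\in\AEx(X)$ for all
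$K\in\mathcal K$.

Proof of (2). By (\ref{cont}) we have $p_1^*\psi\neq0$ in $[X,T]$. Hence
$p_1:X\to S^9$ is not null-homotopic.

Proof of (3). By (1), (2) and Proposition~\ref{ancel}, $X$ is not a $C$-space. By
$(\ast)$ it is not finite-dimensional.
\end{proof}

\section{Weak infinite dimensionality}

\subsection{Joins and suspensions}
For compacta themselves the implication below is probably known to specialists
(compare~\cite{Dr2},\cite{N}). We prove it for arbitrary subspaces.

\begin{thm}\label{wid}
Let $X$ be a compactum with $QS^n\in\AEx(X)$ for some $n\ge1$. Then every subspace
$Y\subset X$ is weakly infinite-dimensional.
\end{thm}

\begin{proof}
Let $(A_i,B_i)$, $i\in\N$, be pairs of disjoint closed subsets of $Y$. Call a
continuous function on a subset of $Y$ {\em $i$-admissible} if it takes values in
$I$, equals $-1$ at the points of $A_i$, and equals $1$ at the points of $B_i$. It
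suffices to find $i$-admissible functions $h_i:Y\to I$ without a common zero,
since the sets $h_i^{-1}(0)$ are then the required partitions.

Taking closures in $X$, put
$$O=X\setminus\bigcup_{i=1}^{2n+2}(\overline A_i\cap\overline B_i).$$
This is an open set containing $Y$. Choose a proper function $\rho:O\to[0,\infty)$
and let $C_j=\rho^{-1}[j,j+1]$. The sets
$$Y'=\bigcup_{j\text{ even}}(Y\cap C_j),\qquad
Y''=\bigcup_{j\text{ odd}}(Y\cap C_j)$$
are closed in $Y$ and cover it, and each of the two unions is a topological sum.
Split $\N$ into two infinite sets $\Lambda'\supset\{1,\dots,n+1\}$ and
$\Lambda''\supset\{n+2,\dots,2n+2\}$.

Fix an even $j$. The sets $\overline A_i\cap C_j$ and $\overline B_i\cap C_j$ are
disjoint for $i\le n+1$. So there is a map $f:C_j\to I^{n+1}$ whose $i$-th
coordinate is $i$-admissible on $Y\cap C_j$. Let $k$ be the number given by
Lemma~\ref{join} below for the compactum $C_j$ and the map $f$. Take $k$ more
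indices from $\Lambda'$, and a map $g:Y\cap C_j\to I^k$ whose coordinates are
admissible for these indices. The lemma gives a map
$$h:Y\cap C_j\to\partial I^{n+1+k}.$$
Its coordinates are admissible for the $n+1+k$ chosen indices and have no common
zero. For the remaining indices of $\Lambda'$ take arbitrary admissible functions
on $Y\cap C_j$.

Doing this for all even $j$ we obtain $i$-admissible functions $h_i$ on $Y'$,
$i\in\Lambda'$, without a common zero. By Tietze's theorem they extend to
$i$-admissible functions on $Y$. In the same way we obtain $i$-admissible functions
$h_i:Y\to I$, $i\in\Lambda''$, without a common zero in $Y''$. The whole family has
no common zero in $Y$.
\end{proof}

The lemma is the analog of the vanishing of a join of Berstein--Hilton invariants
in~\cite{Dr3}.

\begin{lemma}\label{join}
Let $C$ be a compactum with $QS^n\in\AEx(C)$, $n\ge 1$, and let $f:C\to I^{n+1}$
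be a map. Then there is $k\ge1$ with the following property. For every subspace
$E\subset C$ and every map $g:E\to I^k$ there is a map $h:E\to\partial I^{n+1+k}$
such that $h(x)=(f(x),g(x))$ whenever $(f(x),g(x))\in\partial I^{n+1+k}$.
\end{lemma}

\begin{proof}
Identify $S^n=\partial I^{n+1}$, with a vertex $v_0$ as the base point, and
$S^k=I^k/\partial I^k$. Let $A=f^{-1}(S^n)$. Since $QS^n\in\AEx(C)$, there is
$k\ge1$ such that the composition
$$A\stackrel{f}\longrightarrow S^n\longrightarrow\Omega^k(S^n\wedge S^k)$$
is homotopic to the restriction of a map $C\to\Omega^k(S^n\wedge S^k)$. Let
$F:C\times I^k\to S^n\wedge S^k$ be the adjoint of that map.

Consider the closed subset $D=(A\times I^k)\cup(C\times\partial I^k)$ of
$C\times I^k$ and the map
$$u:D\to\partial I^{n+1+k},\qquad u(x,t)=(f(x),t).$$
Let $q:\partial I^{n+1+k}\to S^n\wedge S^k$ be the quotient map collapsing the
subcomplex
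$$(I^{n+1}\times\partial I^k)\cup(\{v_0\}\times I^k).$$
This subcomplex deformation retracts to $\{v_0\}\times I^k$, so $q$ is a homotopy
equivalence. We have $qu(x,t)=f(x)\wedge t$ on $A\times I^k$, and $qu$ sends
$C\times\partial I^k$ to the base point. Hence $q\circ u\simeq F|_D$ by the choice
of $F$. It follows that $u$ is homotopic to a map which extends over $C\times I^k$.
By the homotopy extension theorem, $u$ itself has an extension
$\bar u:C\times I^k\to\partial I^{n+1+k}$.

Put $h(x)=\bar u(x,g(x))$. If $(f(x),g(x))\in\partial I^{n+1+k}$, then
$(x,g(x))\in D$ and $h(x)=(f(x),g(x))$.
\end{proof}

\begin{rem}
For the compactum $C=X$ of Proposition~\ref{X} and $n=2$, the number $k$ is
unbounded as $f$ varies. Otherwise every map of $X$ to some fixed cube would be
inessential, and $X$ would be finite-dimensional. Thus every obstruction dies after
finitely many suspensions, as in Iwase's examples, but no single number of
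suspensions kills them all.
\end{rem}

\subsection{Dimension of the product}

\begin{prop}\label{product}
For compacta $X$ and $Y$,
$$\dim_\pi(X\times Y)\le\dim_\pi X+\dim_\pi Y.$$
\end{prop}

\begin{proof}
For an open set $U\subset X$ let $\pi^m_c(U)$ be the reduced stable cohomotopy of
the one-point compactification $U^+$. We first check that, for $n\ge0$,
\begin{equation}\label{vanish}
\dim_\pi X\le n\iff \pi^m_c(U)=0\ \text{ for all open $U\subset X$ and all $m>n$.}
\end{equation}
For closed $A\subset X$ there is an exact sequence
$$\pi_s^{m-1}(X)\to\pi_s^{m-1}(A)\to\pi_c^m(X\setminus A)\to\pi_s^m(X).$$
It gives the implication from right to left. For the converse it suffices, by the
same sequence, to show that $\pi_s^m(X)=0$ for $m>n$. Restrictions between closed
subsets of $X$ are onto in degree $m-1$. So, by the Mayer--Vietoris sequence, a
class of degree $m$ that vanishes on two closed sets vanishes on their union. Since
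$m>0$, every such class vanishes on a closed neighborhood of each point. By
compactness it is zero.

Let $a=\dim_\pi X$ and $b=\dim_\pi Y$ be finite. For a pointed compactum $W$ let
$DW$ be the spectrum formed by the spaces $\Map_*(W,S^k)$, so that
$\pi_{-m}(DU^+)=\pi_c^m(U)$. The pairing $DW\wedge DW'\to D(W\wedge W')$ is an
equivalence for compact polyhedra by Spanier--Whitehead duality, and hence for all
compacta by (\ref{cont}). Let $U\subset X$ and $V\subset Y$ be open. By
(\ref{vanish}) the spectra $DU^+$ and $DV^+$ have no homotopy groups below the
degrees $-a$ and $-b$ respectively. Therefore $\pi_c^m(U\times V)=0$ for $m>a+b$.

The exact sequence
$$\pi_c^m(G)\oplus\pi_c^m(G')\to\pi_c^m(G\cup G')\to\pi_c^{m+1}(G\cap G')$$
and induction on the number of rectangles give the same vanishing for finite unions
of open rectangles. Every open subset of $X\times Y$ is an increasing union of such
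sets, and $\pi_c^m$ commutes with increasing unions by (\ref{cont}). Now apply
(\ref{vanish}) to $X\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be the compactum of Proposition~\ref{X}. It is not a $C$-space and
$\dim X=\infty$. The dimensions $\dim_\pi X$ and $\dim_\Z X$ are at most 2, and they
equal 2 because $\dim X>1$. By Proposition~\ref{product}, $\dim_\pi X^r\le2r$. By
Theorem~\ref{wid} every subspace of $X^r$ is weakly infinite-dimensional.
\end{proof}

\begin{rem}
We do not settle the question whether the product of two weakly
infinite-dimensional compacta is always weakly infinite-dimensional. By
Proposition~\ref{product} and Theorem~\ref{wid}, a counterexample must have a factor
of infinite stable cohomotopy dimension.
\end{rem}

\section{Subspaces and cell-like maps}

Henderson~\cite{He} constructed an infinite-dimensional compactum without closed
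subsets of finite positive dimension, and Walsh~\cite{W1} constructed one without
any such subsets. Their examples are not weakly infinite-dimensional.

\begin{thm}\label{hered}
There is a compactum $Z$ with $\dim Z>0$ such that every subspace of $Z$ of positive
dimension is weakly infinite-dimensional and is not a $C$-space. In particular,
every nonempty subspace of $Z$ has dimension $0$ or $\infty$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{levin} below to the compactum $X$ of Theorem~\ref{main}. All
subspaces of $X$ are weakly infinite-dimensional, and all finite-dimensional ones
are $C$-spaces by $(\ast)$.
\end{proof}

The lemma and the method of its proof are due to Levin~\cite{L1} and
R.~Pol~\cite{P2}. We give the details for completeness.

\begin{lemma}\label{levin}
If a compactum $X$ is not a $C$-space, then it contains a closed set $Z$ which is not
a $C$-space and in which every nonempty $C$-subspace is zero-dimensional.
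\end{lemma}

\begin{proof}
Let $\U_n$, $n\in\N$, be finite open covers for which property $C$ fails. Call
$S\subset X$ {\em small for} $\Lambda\subset\N$ if $S$ is covered by open sets
$V_{n,U}\subset U$, where $n\in\Lambda$ and $U\in\U_n$, that are pairwise disjoint
for each fixed $n$. Disjoint relatively open subsets of a subspace of a metric
space extend to disjoint open subsets of the whole space. So it is enough to have
such sets open in $S$. In particular, a $C$-subspace is small for every infinite
$\Lambda$, while $X$ is not small for $\N$.

Split $\N$ into infinite sets $\Lambda_0,\Lambda_1,\dots$. Fix a countable base
$\mathcal B$ of nonempty open sets in $X$. Fix also functions $f_j:X\to[0,1]$,
$j\ge1$, such that for each point $x$ and each neighborhood $O$ of $x$ some $f_j$
equals 0 at $x$ and equals 1 outside $O$.

For $j\ge1$ let $\Theta_j$ be the set of functions $w$ which assign to each
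$(n,b)\in\Lambda_j\times\mathcal B$ an element $w(n,b)\in\U_n\cup\{\ast\}$ so that
the open sets
$$V_{n,U}(w)=\bigcup\{b\mid w(n,b)=U\},\qquad U\in\U_n,$$
satisfy $V_{n,U}(w)\subset U$ and are pairwise disjoint for each fixed $n$. Then
$\Theta_j$ is a closed subset of a countable product of finite sets, and we identify
it with a compact subset of $(0,1)$. The sets
$$S_{n,U}=\{x\in f_j^{-1}(\Theta_j)\mid x\in V_{n,U}(f_j(x))\},
\qquad n\in\Lambda_j,\ U\in\U_n,$$
are open in $f_j^{-1}(\Theta_j)$, lie in $U$, and are pairwise disjoint for fixed
$n$. Hence their union is contained in an open set $G_j\subset X$ which is small for
$\Lambda_j$. Put
$$Z=X\setminus\bigcup_{j\ge1}G_j.$$
If $Z$ were small for $\Lambda_0$, then $X$ would be small for $\N$. So $Z$ is not a
$C$-space.

Let $Y\subset Z$ be a $C$-space and let $j\ge1$. Take sets $V_{n,U}$ showing that
$Y$ is small for $\Lambda_j$. Put $w(n,b)=U$ if $b\subset V_{n,U}$, and
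$w(n,b)=\ast$ if there is no such $U$. Then $w\in\Theta_j$ and
$V_{n,U}(w)=V_{n,U}$. Every point of $Y\cap f_j^{-1}(w)$ would lie in some
$S_{n,U}\subset G_j$, so this intersection is empty. Hence $Y\cap f_j^{-1}[0,w)$ is
open and closed in $Y$. By the choice of the functions $f_j$, these sets form a base
of $Y$.
\end{proof}

A cell-like map between compacta cannot raise dimension if its image is a
$C$-space~\cite{An}. This fails for weakly infinite-dimensional images.

\begin{cor}\label{cell}
There is a cell-like map of $S^5$ onto a weakly infinite-dimensional compactum $M$
with $\dim M=\infty$.
\end{cor}

\begin{proof}
Let $X$ be the compactum of Theorem~\ref{main}. By Theorem~\ref{EW} there is a
cell-like map $r:Y\to X$ with $\dim Y\le2$. Embed $Y$ in $S^5$ and let
$M=S^5\cup_rX$. The quotient map $S^5\to M$ is cell-like. The compactum $M$ contains
$X$, so $\dim M=\infty$.

Consider a sequence of pairs of disjoint closed subsets of $M$. The subspace
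$M\setminus X\cong S^5\setminus Y$ has dimension at most 5. By the separation
theorem~\cite{E}, the first six pairs have partitions whose intersection misses
$M\setminus X$. Since $X$ is weakly infinite-dimensional and closed in $M$, the
remaining pairs have partitions in $M$ whose intersection misses $X$. Together these
partitions have empty intersection.
\end{proof}

\end{document}
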